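\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\maj}{\operatorname{maj}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newtheorem{stat}{Statement}
\newtheorem{thm}[stat]{Theorem}
\newtheorem{prop}[stat]{Proposition}
\newtheorem{lemma}[stat]{Lemma}
\parskip\smallskipamount

\begin{document}

\title{A Stable Web with ternary branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<\alpha<\alpha_c\approx1.64$ we construct systems of coalescing $\alpha$-stable processes with ternary branching. They are the scaling limits of the genealogies of weak symmetric perturbations of the long range voter model on $\IZ$. In particular, parity preserving branching annihilating L\'evy flights have a continuum limit, and the spin systems converge to a universal one parameter family of Markov processes.
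\end{abstract}

\maketitle

\section{\Large\bf Introduction}

The Brownian web \cite{A,FINR} is the scaling limit of the genealogy of the one-dimensional voter model. Weak perturbations of that model make lineages branch, and this leads to the Brownian net \cite{SS,NRS,SSY}. When the voter kernel has tails of index $\alpha\in(1,2)$, the unperturbed limit consists of coalescing stable processes. Evans, Morris and Sen \cite{EMS} showed that these come down from infinity. Mountford, Ravishankar and Valle \cite{MRV} built the stable web from them and proved an invariance principle.

We study perturbations that treat the two types alike, such as local competition of Neuhauser--Pacala type \cite{NP} or a majority rule. Such a perturbation survives rescaling only through triples of lineages that stay apart. Invariance principles are known when the limiting lineages cannot meet. The limits are then superprocesses or solutions of reaction diffusion equations \cite{CP,CMP,CDP,H}. Cardy and T\"auber \cite{CT} predicted that the perturbation stays relevant well into the regime where lineages do meet. For L\'evy flights on the line, Vernon and Howard \cite{VH} predicted a correlation length $b^{-1/y}$ at branching rate $b$. They found $y=3-2\alpha$ to one loop order, and suggested that this might be exact. To our knowledge no scaling limit has been constructed in this regime.

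In this paper we construct the limit and prove its universality. The exponent $y$ is the positive root of an explicit equation, which has such a root exactly when $\alpha<\alpha_c$. Numerically $\alpha_c\approx1.64$, rather than $3/2$. Our theorems cover this whole range. Convergence is in finite dimensional distributions. We do not treat $\alpha\ge\alpha_c$ or the long time behaviour of the limit.

The number of branchings along a lineage diverges under the scaling, and near $\alpha_c$ so does the number of nested branchings. There is no monotonicity and no dual web. We expand the semigroup in powers of $b$ and bound each coefficient by an interior regularity estimate. A finite part of the expansion then determines the limit, as in the sewing lemma \cite{FLM}. Our Fourier calculation for three particles follows the zero range method of \cite{STM}. For earlier work on non-colliding heavy tailed walks see \cite{GG}, which is perturbative, and \cite{Y}, which treats $\alpha\le1$.

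\section{\Large\bf The Ancestral Process}

Let $p$ be a symmetric probability on $\IZ$ such that $|x|^{1+\alpha}p(x)$ has a positive limit, with $1<\alpha<2$. We take the limit to be the one for which $\psi(k)=\sum_xp(x)(1-\cos kx)\sim|k|^\alpha$ as $k\to0$.

A \emph{rule} is a function $F:\{\pm1\}^\IZ\to\{\pm1\}$ of finitely many coordinates with $F(-\sigma)=-F(\sigma)$ and $F(+\mathbf 1)=1$. Its support is the set of coordinates on which it really depends. The \emph{singleton} $[x]$ is the rule $\sigma\mapsto\sigma(x)$. A rule with at most two sites in its support is a singleton. A rule with three sites has one of the forms
$$
\sigma_1\sigma_2\sigma_3,\qquad \maj(\sigma_1,\sigma_2,\sigma_3),\qquad\maj(\sigma_1,\sigma_2,-\sigma_3),
$$
which we call types $1$, $2$ and $3$.

Fix a finitely supported measure $\gamma$ on rules, invariant under $x\mapsto-x$, and let $b>0$. In the spin system $(\sigma_t)$, site $x$ copies site $z$ at rate $p(z-x)$, and takes the value $G(\sigma(x+\cdot))$ at rate $b\gamma(G)$. This covers every additional flip rate $b\,c(\sigma(x+\cdot))$ with $c\ge0$ local, invariant under reflection and $\sigma\mapsto-\sigma$, and zero on constant configurations. Indeed one can use the rules $\sigma(0)(1-2\cdot1_{\{c(\sigma)>v\}})$ with Lebesgue measure on $0<v<\max c$.

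Read the Poisson clocks backwards. At each ring, substitute $\sigma(z)$ or $G(\sigma(x+\cdot))$ for the variable $\sigma(x)$. Let $K_{s,t}F$ be the rule obtained from $F$ during the backward time interval $(s,t]$. Then $F(\sigma_t)$ has the law of $(K_{0,t}F)(\sigma_0)$, jointly in $F$.

A \emph{state} is a tuple $A=(F_1,\dots,F_d)$ of rules. Its \emph{sites} are the points of $\bigcup_i\supp F_i$. We write $|A|$ for their number and $\gap(A)\in[1,\infty]$ for the least distance between two of them. The \emph{ancestral process} $K_{0,t}A$ is a Markov chain with generator $L+bB$ and semigroup $Q_t$. For $b=0$ we call it \emph{free} and write $P_t$. The variables are then carried by coalescing walks.

Let $\mathcal S_d$ be the space of states with sites in $\IR$. We say $A_n\to A$ if eventually $A_n$ is the same Boolean expression as $A$, in sites that converge to those of $A$. \emph{Rescaling by $n$} divides space by $n^{1/\alpha}$ and time by $n$.

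Put $\Delta(u)=1+|u|^\alpha+|1+u|^\alpha$ and
$$
\phi(u)=1-\frac1{\Delta(u)}-\frac1{\Delta(-u)},\qquad \Psi(y)=\int_0^\infty(u^y-1)\,\phi(u)\,\frac{du}{u^2}.
$$

\begin{lemma}\label{root}
There is $\alpha_c\in(1,2)$ such that $\Psi$ has a zero in $(0,1)$ if and only if $\alpha<\alpha_c$. This zero is unique.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz,
$$(\Delta(u)-1)(\Delta(-u)-1)\ge(|u|^\alpha+|1-u^2|^{\alpha/2})^2\ge1,$$
so $\phi\ge0$. Also $\phi=O(|u|^\alpha)$ at $0$ and $\phi\to1$ at infinity. Thus $\Psi$ is strictly convex, $\Psi(0)=0$ and $\Psi(1-)=\infty$. So there is a zero, necessarily unique, exactly when
$$
J(\alpha):=\Psi'(0)=\mathrm{p.v.}\int_\IR\Big(\frac{|v|^\alpha}{\Delta(v)}-\frac12\Big)\log|v|\,dv<0 .
$$
For $0<a<1/2$ let $k=(a,1-a,-1)$ and $\omega_i=|k_i|^\alpha/\sum_j|k_j|^\alpha$. The six maps $v=k_i/k_j$ cover $\IR$ once, with $|dv|=da/k_j^2$ and $|v|^\alpha/\Delta(v)=\omega_i$. Since $\sum_i\partial_\alpha\omega_i=0$,
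$$
J'(\alpha)=\int_0^{1/2}\Big(\sum_jk_j^{-2}\Big)\sum_i\partial_\alpha\omega_i\,\log|k_i|\,da .
$$
The last sum is the variance of $\log|k_i|$ under $\omega$, so $J'>0$. At $\alpha=1$ we have $\phi(u)\sim|u|/2$, so $J(1+)=-\infty$ by Fatou's lemma. Finally $J(2)=\int_1^\infty\frac{(u^2-1)\log u}{1+u^2+u^4}\,du>0$.
\end{proof}

The numerical value of $\alpha_c$ is not used below. From now on $1<\alpha<\alpha_c$, $y$ is the zero of $\Psi$, and
$$\theta=1-y/\alpha\in(0,1).$$
Let $q(t)$ be the probability that no two of three independent rate one $p$-walks, started at $-1,0,1$, meet by time $t$.

\begin{thm}\label{main}
The function $q$ is regularly varying with index $-\theta$, and the limits
$$
\lambda_i=\lim_{t\to\infty}\frac{\gamma P_t(\text{rules of type }i)}{q(t)},\qquad i=1,2,3,
$$
exist. For each $\lambda\in[0,\infty)^3$ there are Markov semigroups $\mathcal Q^\lambda$ on the spaces $\mathcal S_d$, depending only on $\alpha$ and $\lambda$, with the following properties.
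\begin{enumerate}
\item[(i)] Let $b=b_n$ with $nq(n)b_n\to1$, and rescale by $n$. If $A_n\to A$, then $K_{0,nt}A_n$ converges in law to $\mathcal Q_t^\lambda(A,\cdot)$. The ancestral processes started at finitely many distinct space-time points converge jointly in finite dimensional distributions.
\item[(ii)] $\mathcal Q^0$ is given by coalescing stable processes. In general, as $t\downarrow0$,
$$\mathcal Q^\lambda_t([0],\text{type }i)=\lambda_i\,\frac{t^{1-\theta}}{1-\theta}+O(t^{2-2\theta}).$$
\item[(iii)] Rescaling $\mathcal Q^\lambda$ by $c>0$ gives $\mathcal Q^{c^{1-\theta}\lambda}$.
\end{enumerate}
\end{thm}

Let $\mathcal M$ be the unit ball of $L^\infty(\IR)$ with the weak-$*$ topology.

\begin{thm}\label{spin}
Let $nq(n)b_n\to1$ and $\xi^n_t(x)=\sigma_{nt}(\lfloor n^{1/\alpha}x\rfloor)$. If $\xi^n_0\to\xi_0$ in $\mathcal M$, then $\xi^n$ converges in finite dimensional distributions to a Markov process $\xi$. Its transition function depends only on $\alpha$ and
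$$\kappa=\lambda_1-\tfrac12\lambda_2+\tfrac12\lambda_3 .$$
Different values of $\kappa$ give different processes: if $\xi_0\equiv a$, then
$$E\xi_t=a-\kappa\,a(1-a^2)\,\frac{t^{1-\theta}}{1-\theta}+O(t^{2-2\theta}).$$
\end{thm}

{\it Remark:} Rules supported on $\{-1,0,1\}$ already produce every $\lambda$, and so every $\kappa\in\IR$. If $\gamma\ne0$ is carried by products of three coordinates, then $K_{0,t}$ maps products to products. Their supports perform the branching annihilating L\'evy flights of \cite{VH}, and Theorem \ref{main} gives their scaling limit, with $\lambda_1>0=\lambda_2=\lambda_3$.

\section{\Large\bf Three Walks}

Fix $\beta\in(\alpha\theta,\alpha)$. Put $\ell_t=(1\vee t)^{1/\alpha}$ and $w(x)=(1+|x|)^\beta$, using the maximum norm for vectors. We need some standard facts about the walk $S$ and its transition function $p_t$. For $\beta'<\alpha$ and $|x|\le\ell_t$,
\begin{gather}
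E\sup_{s\le t}|S_s-S_0|^{\beta'}\le C\ell_t^{\beta'},\qquad p_t\le C/\ell_t,\label{mom}\\
\sum_z|p_t(z+x)-p_t(z)|\,w(z/\ell_t)\le C|x|/\ell_t .\label{grad}
\end{gather}
For \eqref{grad}, split the jumps at size $\ell_t$. The large jumps give a convolution factor with bounded weighted mass. For the small jumps, the characteristic function and its first three derivatives in the variable $\ell_tk$ are $O(e^{-c|\ell_tk|^\alpha})$, so Cauchy--Schwarz and Plancherel apply.

The mean time that the difference of two walks spends at $z$ before hitting $0$ is at most
\begin{equation}\label{green}
\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\cos kz}{\psi(k)}\,dk\le C|z|^{\alpha-1}.
\end{equation}
Finitely many rescaled walks converge to stable processes jointly with their meeting times. Indeed, the meeting times converge in law because the Green functions converge locally uniformly \cite[Section 4]{MRV}, and lower semicontinuity makes the convergence joint. Hence the free process converges in $\mathcal S_d$. We call its limiting semigroup $\mathcal P_t$.

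Let $\Omega\subset\IR^3$ be the set of points with distinct coordinates. Let $X$ be a triple of independent stable processes with exponent $|k|^\alpha$, and $\mathcal L$ its generator. We write $\tau$ for the first collision time, both for $X$ and for a triple $S$ of walks.

\begin{lemma}\label{harm}
There is a continuous function $h$ on $\IR^3$, homogeneous of degree $\alpha\theta$, positive on $\Omega$ and zero elsewhere, with $E_x[h(X_t);\tau>t]=h(x)$.
\end{lemma}

\begin{proof}
Let $k=(v,-v-z,z)=(r_2-r_3,r_3-r_1,r_1-r_2)$ and $c_x(v)=\sum_{a<a'}\cos v(x_a-x_{a'})$. Expanding the determinant gives
$$
\Phi_k(x):=\tfrac12\big|\det(e^{ir_jx_a})\big|^2=\sum_{\rho\in S_3}\cos\Big(\sum_jk_jx_{\rho(j)}\Big)-\sum_jc_x(k_j)+3 .
$$
With $\Gamma=\sum_j|k_j|^\alpha=|z|^\alpha\Delta(v/z)$, define
$$
h_z(x)=\int_\IR\frac{\Phi_k(x)}{\Gamma}\,dv,\qquad h(x)=\int_\IR|z|^{y-2}h_z(x)\,dz .
$$
Comparing two rows shows $\Phi_k\le C(1\wedge z^2|x|^2)$, so $h_z\le C|z|^{1-\alpha}(1\wedge z^2|x|^2)$. Hence $h$ is finite and continuous. It has degree $\alpha-y$, and it vanishes exactly off $\Omega$.

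We compute $\mathcal Lh_z$ as a distribution on $\Omega$. The generator multiplies each term of the sum over $\rho$ by $-\Gamma$. After integration in $v$ these terms give distributions carried by the diagonals, and so does $\int c_x(v)dv$. Since $\mathcal Lc_x(v)=-2|v|^\alpha c_x(v)$, we obtain on $\Omega$
$$
\mathcal Lh_z=2|z|c_x(z)\int\frac{dv}{\Delta(v)}+2\int c_x(v)\Big(\frac{2|v|^\alpha}\Gamma-1\Big)dv .
$$
The even part in $v$ of the last bracket is $-\phi(z/v)$. Moreover
$$
2\int_0^\infty\phi(u)\frac{du}{u^2}=\mathrm{p.v.}\int\frac{1+|1+v|^\alpha-|v|^\alpha}{\Delta(v)}\,dv=\int\frac{dv}{\Delta(v)},
$$
by the symmetry $v\mapsto-1-v$. Against a smooth test function $c_x(v)$ decays rapidly in $v$, so Fubini's theorem gives
$$
\mathcal Lh=-4\Psi(y)\int c_x(v)|v|^{y-1}dv=0\quad\text{on }\Omega .
$$
Apply Dynkin's formula to a mollification of $h$, stopping when two coordinates come within distance $\delta$. Remove the mollification and let $\delta\downarrow0$, using quasi left continuity. All terms are dominated by $C\sup_{s\le t}w(X_s)$, which is integrable.
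\end{proof}

\begin{prop}\label{yag}
The function $q$ is regularly varying with index $-\theta$. There is an exchangeable, reflection invariant probability $\nu$ on $\Omega$, depending only on $\alpha$, such that $\nu(w)<\infty$ and, for $x\in\IZ^3\cap\Omega$,
$$
P_x(S_t/\ell_t\in\cdot\,,\ \tau>t)/q(t)\ \Rightarrow\ H(x)\nu,\qquad 0<H(x)<\infty .
$$
Moreover, for all $x$ and $0\le s\le t$,
\begin{equation}\label{three}
E_x[w(S_t/\ell_t);\tau>t]\le C\,\frac{q(t)}{q(s)}\,w(x/\ell_s).
\end{equation}
\end{prop}

\begin{proof}
For $N>1$ and $t\ge1$ put
\begin{align*}
\mathcal K_Nf(x)&=E_x[f(N^{-1/\alpha}X_{N-1});\tau>N-1],\\
\mathcal K_{N,t}f(x)&=E_{\ell_tx}[f(S_{(N-1)t}/\ell_{Nt});\tau>(N-1)t].
\end{align*}
Let $|f_t|\le w$ and $t\to\infty$. We have three facts.
\begin{enumerate}
\item[(a)] If $f_t$ tends locally uniformly to a continuous $f$, then $\mathcal K_{N,t}f_t\to\mathcal K_Nf$ locally uniformly. The limit is continuous and zero off $\Omega$.
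\item[(b)] In any case, $\mathcal K_{2,t}f_t$ has a subsequence that converges locally uniformly to a continuous function.
\item[(c)] $\mathcal K_{N,t}w\le2N^{-\beta/\alpha}w$ outside a ball that depends only on $N$.
\end{enumerate}
Facts (a) and (c) follow from the invariance principle and \eqref{mom}. For (b), on a compact subset of $\Omega$ neglect collisions before time $\delta t$ and apply \eqref{grad} at that time. Near the diagonals use (a) with $f=w$. The same arguments apply to $\mathcal K_N$.

\emph{The limit operator.} Consider $\mathcal K_2$ on the space $wC_0(\Omega)$, which contains $h$. By (b) and (c) its essential spectral radius is at most $2^{-\beta/\alpha}$. By Lemma \ref{harm} it has the larger eigenvalue $2^{-\theta}$. It maps each nonzero $f\ge0$ to a strictly positive function, because three jumps can reach any open set without a collision. For a positive operator with these properties, the powers divided by those of the spectral radius converge in norm to a strictly positive rank one projection \cite[Section V.5]{Sch}. The positive eigenfunction $h$ must span its range. So, after normalizing $h$, there is a probability $\nu$ with
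\begin{equation}\label{pf}
\sup_{|f|\le w}\ \sup_x|N^\theta\mathcal K_Nf(x)-h(x)\nu(f)|/w(x)\to0\qquad(N=2^j\to\infty).
\end{equation}
The symmetries of $\nu$ follow from its uniqueness.

\emph{Tightness.} Let $m_t$ be the law of $S_t/\ell_t$ on $\{\tau>t\}$, starting from $(-1,0,1)$. Fix a nonzero $f_0\ge0$ in $C_c(\Omega)$, supported away from the coordinate planes, and $\theta<\theta'<\beta/\alpha$. By \eqref{pf}, (a) and (c), there are $N$ and a compact $Z\subset\Omega$ such that for large $t$
$$
\mathcal K_{N,t}w\le N^{-\theta'}w+C1_Z,\qquad\mathcal K_{N,t}f_0\ge N^{-\theta'}f_0+c1_Z .
$$
Hence $m_{Nt}(w)/m_{Nt}(f_0)\le\max\{m_t(w)/m_t(f_0),\,C/c\}$. The ratio is finite and continuous for large $t$, so it stays bounded.

Thus the laws $m_t/q(t)$ are tight, and each limit point $\nu'$ has $\nu'(w)\le C$ and $\nu'(h)\ge c$. By (a), for every $N$, each limit point is the normalized image under $\mathcal K_N$ of another one. So \eqref{pf} gives $m_t/q(t)\Rightarrow\nu$. Then $q(Nt)/q(t)\to\nu\mathcal K_N1$ for all $N>1$. Therefore $q$ is regularly varying, and $N=2$ identifies the index. Also $m_t(h)\sim\nu(h)q(t)$.

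\emph{Other starting points.} Write $\|m\|=|m|(w)$. Given $\delta>0$, fix a large $N=2^j$. By (a)--(c) and \eqref{pf}, for large $t$ every $|f|\le w$ admits a constant $a$ with
$$|\mathcal K_{N,t}f-ah|\le\delta N^{-\theta}w.$$
So $\|e\mathcal K_{N,t}\|\le\delta N^{-\theta}\|e\|$ for signed measures $e$ with $e(h)=0$. Put $\hat m_t=m_t/m_t(h)$, whose norm is bounded. Any $m$ can be written as $a\hat m_t+e$ with $e(h)=0$ and $|a|+\|e\|\le C\|m\|$. Then
$$
m\mathcal K_{N,t}=\frac{m_{Nt}(h)}{m_t(h)}\,(a'\hat m_{Nt}+e'),\qquad e'(h)=0,\qquad|a'-a|+\|e'\|\le C\delta\|e\| .
$$
Take $C\delta\le1/2$ and iterate. The errors $e$ tend to zero, and the coefficients $a$ converge and stay bounded by $C\|m\|$. Intermediate times and bounded times cost only a constant factor. This proves \eqref{three} and the convergence. Finally $H>0$, since $(-1,0,1)$ can be reached from $x$ without a collision.
\end{proof}

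For states $A,A'$ of the same length and a signed measure $\pi$, put
\begin{gather*}
D(A,A')=\max_i\max_{z\in\supp F_i'}\operatorname{dist}(z,\supp F_i),\\
W^A_r=w(D(A,\cdot)/r),\qquad\|\pi\|_{A,t}=|\pi|(W^A_{\ell_t}).
\end{gather*}
The function $D$ satisfies the triangle inequality, so $W_r^A\le W_r^A(A')W_r^{A'}$. We omit $A$ from the norm when $A=[0]$. A signed measure on rules is \emph{balanced} if it is reflection invariant and has total mass zero. The basic example is $\mu_0=\gamma-\gamma(1)\delta_{[0]}$.

The symbol $\lesssim$ hides a factor $CM^C$, where $M$ bounds the number of sites of the states involved. The \emph{dyadic times between $s$ and $t$} are $t,t/2,\dots$, ending with the first one that is at most $2s+1$. The sum over them of a regularly varying function of positive index, such as $q(t)\ell_t^\beta$, is at most a constant times its value at $t$.

\begin{lemma}\label{bal}
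If $\mu$ is balanced and $s\le t$, then $\|\mu P_t\|_t\lesssim\frac{q(t)}{q(s)}\|\mu\|_s$.
\end{lemma}

\begin{proof}
A balanced measure $e$ on singletons is a combination of the measures $\delta_{[x]}+\delta_{[-x]}-2\delta_{[0]}$. Use \eqref{grad} on both factors of $p_{t/2}*p_{t/2}$ when $|x|\le\ell_{t/2}$, and \eqref{mom} otherwise. This gives
\begin{equation}\label{smooth}
\|eP_t\|_t\le C(\ell_s/\ell_t)^\beta\|e\|_s .
\end{equation}
Next start $M$ coalescing walks $S^i$ from $x$. If at least three remain at time $t$, the one farthest from $0$ belongs to a triple that has not collided. So by \eqref{three},
\begin{equation}\label{many}
E[\max_iw(S^i_t/\ell_t);\text{ at least three remain}]\le CM^3\,\frac{q(t)}{q(s)}\,w(x/\ell_s).
\end{equation}
Let $\|\mu\|_s=1$. Let $\rho_a$ be the part of $\mu P_a$ off the singletons, and put $\bar\rho_a=\rho_a-\rho_a(1)\delta_{[0]}$ and $e_a=\mu P_a-\bar\rho_a$. By \eqref{many}, $\|\bar\rho_a\|_a\lesssim q(a)/q(s)$ for $a\ge s$. The measure
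$$e_{2a}-e_aP_a=\bar\rho_aP_a-\bar\rho_{2a}$$
is balanced, is carried by singletons, and obeys the same bound. So does $e_a$ at the last dyadic time. Summing over the dyadic times and using \eqref{smooth},
$$\|e_t\|_t\lesssim\sum_a(\ell_a/\ell_t)^\beta\, q(a)/q(s)\lesssim q(t)/q(s).\qedhere$$
\end{proof}

Let $\nu_i$ be the law of a rule of type $i$ placed at a triple with law $\nu$. A superscript $\eta$ on a measure will denote dilation of space by $\eta^{1/\alpha}$.

\begin{lemma}\label{first}
The limits $\lambda_i$ exist. After rescaling by $t$, the measures $\mu_0P_t/q(t)$ have bounded and tight total variations on $\mathcal S_1$. They converge weakly to
\begin{equation}\label{mfrak}
\mathfrak m=\lim_{\eta\downarrow0}\ \eta^{-\theta}\sum_i\lambda_i(\nu_i^\eta-\delta_{[0]})\mathcal P_{1-\eta},
\end{equation}
where the limit is in total variation.
\end{lemma}

\begin{proof}
Finner's inequality \cite{F} states that $E\prod_If_I^{1/3}\le\prod_I(Ef_I)^{1/3}$, when $I$ runs over the triples among four independent variables and $f_I\ge0$ depends only on those in $I$. Take $f_I=w(S^I_s/\ell_s)1_{\{\tau_I>s\}}$. It follows that the part of $\gamma P_s$ with at least four sites has norm at most $Cq(s)^{4/3}$.

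Use the notation of the last proof, with $\mu=\mu_0$. By \eqref{many}, that part contributes at most $Cq(s)^{1/3}q(t)$ to $\rho_t$ for $t\ge2s$. Proposition \ref{yag} and dominated convergence apply to the part with three sites. Letting $t\to\infty$ and then $s\to\infty$, we get $\rho_t/q(t)\Rightarrow\sum_i\lambda_i\nu_i$.

The singleton part is tight by Lemma \ref{bal}. Finally
$$\mu_0P_t=\bar\rho_{\eta t}P_{t-\eta t}+e_{\eta t}P_{t-\eta t}.$$
After division by $q(t)$, the first term converges to the expression in \eqref{mfrak}. By \eqref{smooth}, the second has variation $O(\eta^{\beta/\alpha-\theta})$ in the limit.
\end{proof}

\section{\Large\bf The Expansion}

Put $g(t)=1+\int_0^tq$ and $\epsilon_t=bg(t)$. Then $g(t)\asymp(1\vee t)q(t)$ is regularly varying with index $1-\theta>0$. We consider only times with $\epsilon_t\le C_0$. Constants may depend on $C_0$, on the order $m$, and on constants hidden in hypotheses. They do not depend on $b$ or on the times.

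Define signed kernels by $T^0_t=P_t$ and
$$
T_t^{m+1}=b\int_0^tP_sBT^m_{t-s}\,ds .
$$
They satisfy $T^m_{s+t}=\sum_iT^i_sT_t^{m-i}$, and $T^m$ adds at most $Cm$ sites.

A sequence $u=(u_0,\dots,u_m)$ of functions of time and state is a \emph{solution} on a set if, on that set,
$$\partial_tu_j=Lu_j+bBu_{j-1},\qquad u_{-1}=0.$$
Write $|u|=\max_j|u_j|$. Let $\mathbf T_t$ act on sequences by $(\mathbf T_tu)_j=\sum_iT_t^iu_{j-i}$. For states $(F,E)$, with $F$ a rule and $E$ a possibly empty tuple, let $\widetilde{\mathbf T}_t=\mathbf T_t\otimes\mathbf T_t$ evolve $F$ and $E$ independently. The joint and independent generators agree when $F$ and $E$ have no common site. So $\widetilde{\mathbf T}_tu$ is a solution on the set of such states.

\begin{prop}\label{reg}
The following hold for each $m\ge0$.
\begin{enumerate}
\item[(i)] $\|T_t^m(A,\cdot)\|_{A,t}\lesssim\epsilon_t^m$.
\item[(ii)] If $\mu$ is balanced and $s\le t$, then $\|\mu T_t^m\|_t\lesssim\epsilon_t^m\frac{q(t)}{q(s)}\|\mu\|_s$.
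\item[(iii)] Let $u$ be a solution on $[0,t]\times\{D(A,\cdot)\le r\}$ that vanishes there at time $0$, with $|u|\lesssim W^A_r$ everywhere. Then $|u(t,A)|\lesssim(\ell_t/r)^\beta$.
\item[(iv)] Let $A=([0],E_0)$, where $E_0$ consists of singletons at distance at least $\ell_t$ from $0$. Let $u$ be a solution on $[0,t]\times\{D(A,\cdot)\le\ell_t\}$, with $|u|\lesssim W^A_{\ell_t}$ everywhere. If $s\le s'\le t$, $\mu$ is balanced and $\|\mu\|_s=\|\pi\|_{E_0,s}=1$, then
\begin{align}
\big|(\mu\otimes\pi)\big(u(t)-\widetilde{\mathbf T}_{s'}u(t-s')\big)\big|&\lesssim\frac{q(s')}{q(s)}\Big(\frac{\ell_{s'}}{\ell_t}\Big)^\beta,\label{tel}\\
|(\mu\otimes\pi)u(t)|&\lesssim q(t)/q(s).\label{int}
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}
For $m=0$, (i) follows from \eqref{mom}, and (ii) is Lemma \ref{bal}. For (iii), run the free process $A_s$ from $A$. Stop it at the time $\varsigma$ when $D(A,A_s)$ first exceeds $r/2$, or at $t$ if that comes first. Then
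\begin{equation}\label{exit}
E|u(t-\varsigma,A_\varsigma)|\lesssim r^{-\beta}E\sup_{s\le t}D(A,A_s)^\beta\lesssim(\ell_t/r)^\beta,
\end{equation}
and Dynkin's formula gives (iii).

Now assume (i) and (iii) up to order $m$. We deduce (ii) and (iv) at order $m$, and then (i) and (iii) at order $m+1$.

\emph{Proof of (ii).} Let $m\ge1$ and $\|\mu\|_s=1$. The measure
$$\mu T^m_{2a}-\mu T_a^mP_a=\sum_{i<m}\mu T^i_aT_a^{m-i}$$
is balanced. By (i) and the lower orders of (ii), its norm at scale $a\ge s$ is $\lesssim\epsilon_a^mq(a)/q(s)$. By (i), the same is true of $\mu T_a^m$ at the last dyadic time. Propagate each of these measures to time $t$ by Lemma \ref{bal}, and use $\sum_a\epsilon_a^m\le C\epsilon^m_t$.

\emph{Proof of (iv).} Cut $[0,s']$ at the dyadic times between $s$ and $s'$. For one of the resulting intervals $[a,a']$ put
$$
v(z)=u(t-a'+z)-\widetilde{\mathbf T}_zu(t-a'),\qquad0\le z\le a'-a .
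$$
Then $v(0)=0$, and $|v|\lesssim W^A_{\ell_t}$ by (i). On $\{D(A,\cdot)<\ell_t/2\}$ the two parts of a state have no common site, so $v$ is a solution there.

Apply (iii), with radius $\ell_t/5$, at each state with $D(A,\cdot)\le\ell_t/4$. At the other states use $|v|\lesssim W^A_{\ell_t}$. We obtain, everywhere,
$$
|v(a'-a)|\lesssim(\ell_{a'}/\ell_t)^\beta\,W^A_{\ell_{a'}} .
$$
By (i) and (ii), each coefficient of $(\mu\otimes\pi)\widetilde{\mathbf T}_a$ has $\|\cdot\|_{A,a'}$-norm $\lesssim q(a')/q(s)$. Hence
$$
\big|(\mu\otimes\pi)\big(\widetilde{\mathbf T}_au(t-a)-\widetilde{\mathbf T}_{a'}u(t-a')\big)\big|\lesssim\frac{q(a')}{q(s)}\Big(\frac{\ell_{a'}}{\ell_t}\Big)^\beta .
$$
Summing gives \eqref{tel}. Taking $s'=t$ and using (i) and (ii) again gives \eqref{int}.

\emph{A consequence of (iv).} Let $A$ be any state. Let $u$ be a solution on $[0,t]\times\{D(A,\cdot)\le\ell_t\}$ with $|u|\lesssim W^A_{\ell_t}$. We claim that
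\begin{equation}\label{Bu}
|Bu(t,A)|\lesssim q\big(t\wedge\gap(A)^\alpha\big).
\end{equation}
Translate a given site of $A$ to $0$, and let $E_0$ list the singletons at the other sites. Let $A\circ(F,E)$ be the result of substituting $F$ for $\sigma(0)$ and the components of $E$ for the other variables. This operation commutes with the dynamics, and $D(A,A\circ(F,E))\le D(([0],E_0),(F,E))$. So
\begin{equation}\label{U}
U(s,F,E)=u(s,A\circ(F,E))
\end{equation}
satisfies the hypotheses of (iv) on the final time interval of length $t\wedge\gap(A)^\alpha$. The given site contributes $(\mu_0\otimes\delta_{E_0})U(t)$ to $Bu(t,A)$. Thus \eqref{int} with $s=0$ proves \eqref{Bu}.

We also need the following bound for the free process:
\begin{equation}\label{occ}
E\int_0^tW^A_{\ell_t}(A_s)\,q\big((t-s)\wedge\gap(A_s)^\alpha\big)\,ds\lesssim g(t).
\end{equation}
Let $Z$ be the difference of two walks, killed at $0$. By \eqref{green}, from any starting point,
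$$E\int_0^tq(|Z_s|^\alpha)ds\le tq(t)+C\sum_{1\le z\le\ell_t}z^{\alpha-1}q(z^\alpha)\le Cg(t).$$
By the Markov property the $k$th moment of this integral is at most $k!(Cg(t))^k$. H\"older's inequality, \eqref{mom} and a sum over pairs give \eqref{occ}.

\emph{Proof of (i) at order $m+1$.} By homogeneity in $b$ we may assume $\epsilon_t=1$. Let $|f|\le W^A_{\ell_t}$. Then $u_j(s)=T^j_sf$, $j\le m$, is a solution everywhere, and $|u|\lesssim W^A_{\ell_t}$. We have
$$T^{m+1}_tf(A)=bE\int_0^tBu_m(t-s,A_s)\,ds.$$
Apply \eqref{Bu} at $A_s$ to $u/W^A_{\ell_t}(A_s)$, and then \eqref{occ}. The result is $\lesssim bg(t)=1$.

\emph{Proof of (iii) at order $m+1$.} We may assume $r\ge4\ell_t$. Apply (iii) at order $m$, with radius $r/4$. It gives $|u_j|\lesssim(\ell_t/r)^\beta$ on $\{D(A,\cdot)\le3r/4\}$ for $j\le m$. So if $D(A,A')\le r/2$, then $|u_j|\lesssim(\ell_t/r)^\beta W^{A'}_{\ell_t}$ everywhere. By Dynkin's formula,
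$$
u_{m+1}(t,A)=Eu_{m+1}(t-\varsigma,A_\varsigma)+bE\int_0^\varsigma Bu_m(t-s,A_s)\,ds .
$$
Both terms are $\lesssim(\ell_t/r)^\beta$, the first by \eqref{exit} and the second by \eqref{Bu} and \eqref{occ}.
\end{proof}

\begin{prop}\label{rem}
For each $m\ge0$, the kernel $R_t=Q_t-\sum_{j\le m}T^j_t$ satisfies $|R_t|(A,1)\lesssim\epsilon_t^{m+1}$.
\end{prop}

\begin{proof}
By Proposition \ref{reg}(i) we may assume $(m+1)(1-\theta)>1$. For $t\le1$ the bound follows from Duhamel's formula $R_t=b\int_0^tT^m_sBQ_{t-s}ds$. With $Y_t=Q_t-R_t$,
$$
R_{2t}=R_tQ_t+Y_tR_t+(Y_t^2-Y_{2t}),
$$
and the bracket contains only terms of order greater than $m$. So $r(t,M)=\sup_{|A|\le M}|R_t|(A,1)$ satisfies
$$
r(2t,M)\le(2+CM^C\epsilon_t)\,r(t,M+C)+CM^C\epsilon_t^{m+1}.
$$
Choose $c<1-\theta$ with $(m+1)c>1$. Along the dyadic times between $0$ and $t$ we have $\epsilon_{2^{-i}t}\le C2^{-ci}\epsilon_t$. Iteration gives
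$$
r(t,M)\le C\exp(CM^C\epsilon_t)\sum_i2^i(M+Ci)^C\,2^{-ci(m+1)}\epsilon_t^{m+1}.
$$
This is the claim when $M^C\epsilon_t\le1$. Otherwise it follows from $r(t,M)\lesssim1$.
\end{proof}

From now on we fix $m$ with $(m+1)(1-\theta)>1$, and we take $b=b_n$ with $nq(n)b_n\to1$. Thus $\epsilon_{nt}\to t^{1-\theta}/(1-\theta)$.

\begin{prop}\label{size}
For all $k\ge1$ and $t$ there is $C$, independent of $n$, such that $E|K_{0,s}A|^k\le C|A|^k$ for $s\le nt$.
\end{prop}

\begin{proof}
Consider a ring of the clock of $G$ at $(x,r)$. Call it \emph{open at time $s$} if the rules $K_{r,s}[z]$, $z\in x+\supp G$, take at least three values. We first show that
\begin{equation}\label{open}
P(\text{a ring at time $0$ is open at time }s)\le Cq(s),\qquad s\le n .
\end{equation}
It suffices to start from three fixed singletons and bound the probability that the three components stay pairwise different. Once lost, this property is never regained. Under the free dynamics it requires three surviving walks.

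Cut $[0,s]$ at the dyadic times, and write $Q=P+V+R$ on each interval, with $V=T^1+\dots+T^m$. Expand the product up to the first factor $R$, if there is one, and bound the probability of the remaining evolution by $1$. Use weighted norms centred at $0$, restricted to states with pairwise different components.

By \eqref{many}, a run of factors $P$ from time $a$ to time $a'$ multiplies the norm by $\lesssim q(a')/q(a)$. A factor $V$ on $[a,a']$ with $a'=2^{-i}s$ multiplies it by $\lesssim2^{-ci}q(a')/q(a)$. A factor $R$ there multiplies the mass by $\lesssim\epsilon_{a'}^{m+1}\le C2^{-ci}q(s)/q(a)$. Here $c>0$ is small.

A term with $l$ factors $V$ involves states with at most $C(l+1)$ sites, and these factors have distinct indices $i$. So the total is at most
$$
Cq(s)\sum_{l\ge0}(C(l+1))^{C(l+1)}\,2^{-cl(l-1)/2}\le C'q(s),
$$
which proves \eqref{open}.

When a ring ceases to be open, its inputs take at most two values. A rule on two sites is a singleton, so the output equals one of the inputs from then on. Choose such an input at that moment.

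Build a tree $\mathcal T_s$ from $(0,0)$ up to time $s$ as follows. Follow the voter arrows. At a ring that is open at time $s$ follow all inputs, and at any other ring follow the chosen input. Let $N_s$ be the number of leaves, counted with multiplicity, and $N_s(x)$ the number at $x$. Then $N$ is adapted and $|K_{0,s}[0]|\le N_s$. Its moments are locally bounded in time, by comparison with the tree that follows all inputs.

For $r\le s$, the part of $\mathcal T_s$ up to time $r$ is a subtree of $\mathcal T_r$. Also $\mathcal T_s$ branches only at open rings. Therefore
$$
N_s^k\le1+C_k\sum_{(x,r)\text{ open at }s}N_{r-}(x)\,N_{r-}^{k-1}.
$$
Whether a ring is open depends only on later clocks. So \eqref{open} gives
$$EN_s^k\le1+C_kb\int_0^sEN_r^k\,q(s-r)\,dr.$$
Hence $EN_s^k\le2$ for $s\le c_kn$ and large $n$. By Minkowski's inequality $E|K_{0,s}A|^k\le2|A|^k$ for such $s$, and the Markov property completes the proof.
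\end{proof}

\section{\Large\bf Convergence in Distribution}

In this section space is rescaled by $n^{1/\alpha}$. We say that $f_n\to f$ \emph{continuously} if $f_n(A_n)\to f(A)$ whenever lattice states $A_n$ tend to $A$ in $\mathcal S_d$.

\begin{lemma}\label{coef}
Let $|f_n|\le1$ and $f_n\to f$ continuously. For all $j$ and $t>0$, the functions $T^j_{nt}f_n$ converge continuously. The limit $\bar u_j(t)$ depends on $p$ and $\gamma$ only through $\alpha$ and $\lambda$.
\end{lemma}

\begin{proof}
The case $j=0$ is the convergence of the free process. Assume the claim for $j$, and put $u_i(s)=T^i_sf_n$. We first show that $Bu_j(nt)/q(n)$ converges continuously.

Let $A_n\to A$, fix one of the sites, and define $U$ by \eqref{U}. Proposition \ref{reg}(iv) applies on time intervals of length $cn$, where $c>0$ depends on $A$ and $t$. For small $\eta$, \eqref{tel} shows that the site contributes to $Bu_j(nt,A_n)$ the amount
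$$
\sum_{i+i'\le j}(\mu_0T^i_{\eta n}\otimes\delta_{E_0}T^{i'}_{\eta n})\,U_{j-i-i'}(nt-\eta n)+O\big(q(\eta n)\eta^{\beta/\alpha}\big).
$$
By \eqref{int} with $s=\eta n$, together with parts (i) and (ii), the terms with $i+i'\ge1$ are $O(q(n)\epsilon_{\eta n})$. The remaining term, divided by $q(n)$, tends to
\begin{equation}\label{gen}
\eta^{-\theta}\iint\bar u_j\big(t-\eta,A\circ(F,E)\big)\,\mathfrak m^\eta(dF)\,\mathcal P_\eta(E_0,dE).
\end{equation}
This follows from Lemma \ref{first} and the induction hypothesis. Indeed $A\circ(F,E)$ is continuous wherever $F$ and $E$ have no common site, and the sites of $E$ have diffuse laws in the limit. The errors, divided by $q(n)$, are asymptotically $O(\eta^{\beta/\alpha-\theta}+\eta^{1-\theta})$. So the contribution of the site, divided by $q(n)$, converges to the limit of \eqref{gen} as $\eta\downarrow0$.

Now let $A^n_s$ be the free process started from $A_n$. Then
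$$
u_{j+1}(nt,A_n)=nb_n\int_0^tE\,Bu_j(nt-ns,A^n_{ns})\,ds .
$$
By \eqref{Bu} and \eqref{green}, the region where $(nt-ns)\wedge\gap(A^n_{ns})^\alpha\le\delta n$, in lattice units, contributes $O(g(\delta n)/g(n))$. This is small with $\delta$. Elsewhere $nb_nBu_j$ is bounded and converges continuously. The convergence of the free process completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertions are in Proposition \ref{yag} and Lemma \ref{first}. Let $f_n\to f$ as in Lemma \ref{coef}, and let $\delta=t/N$. Define $f_n^0=f_n$ and
$$
f_n^{i+1}=(-1)\vee\Big(\sum_{j\le m}T^j_{n\delta}f^i_n\Big)\wedge1 .
$$
By Lemma \ref{coef}, $f_n^N$ converges continuously, and the limit depends on the model only through $\alpha$ and $\lambda$. By Proposition \ref{rem}, $|f_n^{i+1}-Q_{n\delta}f^i_n|\lesssim\epsilon_{n\delta}^{m+1}$. Telescoping and using Proposition \ref{size}, we get
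$$
\limsup_n|Q_{nt}f_n(A_n)-f^N_n(A_n)|\le C|A|^CN^{1-(m+1)(1-\theta)}.
$$
The right side tends to $0$ as $N\to\infty$. So $Q_{nt}f_n$ converges continuously, to a limit that depends on the model only through $\alpha$ and $\lambda$.

We check that the laws $Q_{nt}(A_n,\cdot)$ are tight in $\mathcal S_d$. The number of sites is tight by Proposition \ref{size}. By Propositions \ref{reg}(i) and \ref{rem}, a step of length $n\delta$ has $D>z\ell_{n\delta}$ with probability $\lesssim z^{-\beta}+\epsilon_{n\delta}^{m+1}$. Sum over the $N$ steps, and choose first $N$ and then $z$. This shows that the positions are tight.

The last step can be replaced by a free one at a cost $O(\epsilon_{n\delta})$. By \eqref{mom}, it is then unlikely that two sites are close, or that a site is close to a given point. This gives tightness, and shows that the limiting sites have diffuse laws.

So the limit is a Markov kernel $\mathcal Q^\lambda_t$. Continuous convergence gives the semigroup property and the convergence of finite dimensional distributions. Starting a new ancestral process amounts to appending a singleton to the state. This map is almost surely continuous under the limit law, and (i) follows.

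For (ii), the choice $\gamma=0$ gives $\mathcal Q^0=\mathcal P$. In general, by translation invariance and Karamata's theorem,
$$
T^1_{nt}([0],\text{type }i)=b_n\int_0^{nt}\gamma P_s(\text{type }i)\,ds\ \to\ \lambda_i\frac{t^{1-\theta}}{1-\theta}.
$$
Now apply Proposition \ref{rem} at order one. The same argument shows that rules with four or more sites have limiting probability $O(t^{2-2\theta})$.

For (iii), note that $cn\,q(cn)\,b_n\to c^{1-\theta}$, and apply (i) at scale $cn$ to the measure $c^{1-\theta}\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
Let $\Pi(A)$ be the product of the components of $A$. Call $f$ \emph{linear} if $\sum_ka_kf(A_k)=0$ whenever $\sum_ka_k\Pi(A_k)=0$ as a function of $\sigma$. Substitutions preserve such relations. So $P_t$, $T_t^j$ and $Q_t$ preserve linearity, and so do continuous limits.

We claim that for bounded, continuous, linear $f$, the function $\mathcal Q^\lambda_tf$ depends on $\lambda$ only through $\kappa$. Let $\nu_0$ be the law of the singleton at the first coordinate of $\nu$. We have
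$$\maj(\sigma_1,\sigma_2,\pm\sigma_3)=\tfrac12(\sigma_1+\sigma_2\pm\sigma_3\mp\sigma_1\sigma_2\sigma_3),$$
and $\nu$ is exchangeable. So on functions that are affine in the rule,
$$
\sum_i\lambda_i(\nu_i-\delta_{[0]})=\kappa(\nu_1-\nu_0)+\Big(\sum_i\lambda_i\Big)(\nu_0-\delta_{[0]}).
$$
The last term is balanced and carried by singletons. By the continuum form of \eqref{smooth}, it does not contribute to \eqref{mfrak}.

For linear $f$ the integrand in \eqref{gen} is affine in $F$. By induction, every $\bar u_j$ depends only on $\kappa$. So if $\lambda$ and $\lambda'$ have the same $\kappa$, Proposition \ref{rem} gives
$$|\mathcal Q_\delta^\lambda f-\mathcal Q_\delta^{\lambda'}f|\lesssim\delta^{(m+1)(1-\theta)}\sup|f|.$$
Telescope over $t/\delta$ steps, use Proposition \ref{size}, and let $\delta\to0$. This proves the claim.

Now put $f_n(A)=\Pi(A)(\sigma_0)$, where $\sigma_0$ is the $n$th initial configuration. By duality, the moments of $\xi^n_t$ against test functions are integrals of $Q_{nt}f_n([x_1],\dots,[x_d])$.

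For $\delta>0$, the functions $P_{n\delta}f_n$ converge continuously to a limit determined by $\xi_0$. To see this, let the walks move independently during the last $\eta n$ units of time. The error is at most the probability of a meeting in that period, which is small with $\eta$. The conditional expectation over that period is a multilinear function of values of $p_{\eta n}*\sigma_0$. These converge locally uniformly, by the local limit theorem.

By Propositions \ref{rem} and \ref{size},
$$Q_{nt}f_n=Q_{n(t-\delta)}P_{n\delta}f_n+O(\epsilon_{n\delta}).$$
Hence all moments converge, to limits that depend only on $\alpha$, $\kappa$, $t$ and $\xi_0$. So the law of $\xi_t^n$ converges whenever $\xi_0^n$ does. Since $\mathcal M$ is compact and metrizable, the limiting kernels form a Markov semigroup and the finite dimensional distributions converge.

Finally, start from independent spins of mean $a$. A singleton then has mean $a$. A rule of type $1$, $2$ or $3$ has mean $a-c\,a(1-a^2)$, with $c=1$, $-\frac12$ or $\frac12$ respectively. The expansion of $E\xi_t$ follows from the proof of Theorem \ref{main}(ii).
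\end{proof}

\begin{thebibliography}{FINR}
\bibitem[A]{A} R. Arratia, \emph{Coalescing Brownian motions on the line}, Ph.D. thesis, University of Wisconsin, 1979.
\bibitem[CT]{CT} J. Cardy and U. T\"auber, Field theory of branching and annihilating random walks, \emph{J. Stat. Phys.} 90 (1998).
\bibitem[CDP]{CDP} J. T. Cox, R. Durrett and E. Perkins, Voter model perturbations and reaction diffusion equations, \emph{Ast\'erisque} 349 (2013).
\bibitem[CMP]{CMP} J. T. Cox, M. Merle and E. Perkins, Coexistence in a two-dimensional Lotka--Volterra model, \emph{Electron. J. Probab.} 15 (2010).
\bibitem[CP]{CP} J. T. Cox and E. Perkins, Rescaled Lotka--Volterra models converge to super-Brownian motion, \emph{Ann. Probab.} 33 (2005).
\bibitem[EMS]{EMS} S. Evans, B. Morris and A. Sen, Coalescing systems of non-Brownian particles, \emph{Probab. Theory Related Fields} 156 (2013).
\bibitem[FLM]{FLM} D. Feyel, A. de La Pradelle and G. Mokobodzki, A non-commutative sewing lemma, \emph{Electron. Commun. Probab.} 13 (2008).
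\bibitem[F]{F} H. Finner, A generalization of H\"older's inequality and some probability inequalities, \emph{Ann. Probab.} 20 (1992).
\bibitem[FINR]{FINR} L. R. G. Fontes, M. Isopi, C. M. Newman and K. Ravishankar, The Brownian web: characterization and convergence, \emph{Ann. Probab.} 32 (2004).
\bibitem[GG]{GG} I. Goncharenko and A. Gopinathan, Vicious L\'evy flights, arXiv:1007.2008.
\bibitem[H]{H} H. He, Rescaled Lotka--Volterra models converge to super stable processes, arXiv:0809.4520.
\bibitem[MRV]{MRV} T. Mountford, K. Ravishankar and G. Valle, A construction of the Stable Web, arXiv preprint, 2018.
\bibitem[NP]{NP} C. Neuhauser and S. Pacala, An explicitly spatial version of the Lotka--Volterra model with interspecific competition, \emph{Ann. Appl. Probab.} 9 (1999).
\bibitem[NRS]{NRS} C. M. Newman, K. Ravishankar and E. Schertzer, Perturbations of voter model in one-dimension, \emph{Electron. J. Probab.} 22 (2017).
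\bibitem[Sch]{Sch} H. H. Schaefer, \emph{Banach Lattices and Positive Operators}, Springer, 1974.
\bibitem[STM]{STM} G. V. Skorniakov and K. A. Ter-Martirosian, Three body problem for short range forces I, \emph{Sov. Phys. JETP} 4 (1957).
\bibitem[SS]{SS} R. Sun and J. M. Swart, The Brownian net, \emph{Ann. Probab.} 36 (2008).
\bibitem[SSY]{SSY} R. Sun, J. M. Swart and J. Yu, Universality of the Brownian net, arXiv:2401.09370.
\bibitem[VH]{VH} D. Vernon and M. Howard, Branching and annihilating L\'evy flights, arXiv:cond-mat/0011475.
\bibitem[Y]{Y} J. Yu, Sharp asymptotics for $N$-point correlation functions of coalescing heavy-tailed random walks, arXiv:2505.05000.
\end{thebibliography}

\end{document}
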